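\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,amscd}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\FJ}{\mathcal{FJ}}
\newcommand{\uE}{\underline{E}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\wh}[1]{{\widehat{#1}}}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Hom}{Hom}
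\DeclareMathOperator{\id}{id}

\begin{document}

\title[Center without virtual circle actions]{Aspherical manifolds with center and no virtual circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conner and Raymond conjectured that a closed aspherical manifold whose fundamental group has nontrivial center admits a circle action. Cappell, Weinberger, and Yan disproved this, leaving open whether some finite cover must admit one. We show that the answer is no in every dimension $n \geq 7$ with $n \not\equiv 2 \pmod 4$. To build the examples, we fill a circle bundle over a fake connected sum of projective spaces by a compact aspherical manifold, and place the filling where no finite cover can unwrap it. A surgery obstruction then rules out all continuous circle actions.
\end{abstract}

\maketitle

This paper is about circle actions on closed aspherical manifolds. Manifolds are topological unless we say otherwise, and actions are only assumed to be continuous.

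If a circle acts nontrivially on a closed aspherical manifold, then an orbit represents a central element of infinite order in the fundamental group \cite{CR70}. The {\em Conner-Raymond Conjecture} is the converse: if the fundamental group of a closed aspherical manifold has nontrivial center, then the manifold admits a nontrivial circle action. It is the analogue in all dimensions of the Seifert fiber space theorem for 3-manifolds.

Cappell, Weinberger, and Yan \cite{CWY} gave counterexamples in high dimensions. These are mapping tori of homeomorphisms which have order two up to homotopy, so each has a double cover which is homotopy equivalent to a product with a circle. This leaves the virtual form of the conjecture (see \cite{Lu14}).

\begin{question}
If the fundamental group of a closed aspherical manifold has nontrivial center, does some finite cover admit a nontrivial circle action?
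\end{question}

Our main result is a negative answer. Two groups are {\em commensurable} if they have isomorphic subgroups of finite index.

\begin{maintheorem} \label{main}
Let $n \geq 7$ with $n \not\equiv 2 \pmod 4$. There is a closed aspherical $n$-manifold $M$ with the following properties.
\begin{enumerate}
\item Every finite index subgroup of $\pi_1M$ has infinite cyclic center.
\item No finite cover of $M$ admits a nontrivial circle action. More generally, neither does any closed aspherical manifold whose fundamental group is commensurable with $\pi_1M$.
\end{enumerate}
\end{maintheorem}

The stronger form of the conjecture asks for a torus action which realizes the whole center. This fails virtually with no congruence condition.

\begin{maincorollary} \label{tori}
For every $n \geq 7$ there is a closed aspherical $n$-manifold whose fundamental group has center $\Z^r$, with $r = 1$ or $2$, and which has no finite cover with an effective $T^r$-action.
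\end{maincorollary}

We do not settle the Question when $n \leq 6$ or $n \equiv 2 \pmod 4$; see Remark \ref{dimensions}.

A space $X$ is a {\em manifold factor of dimension $d$} if $X \times \R^r$ is a $(d+r)$-manifold without boundary for some $r \geq 1$. A circle action on a closed aspherical manifold lifts to a flow on the universal cover, and the space of flow lines is a contractible manifold factor. Both results above are deduced from the following theorem.

\begin{maintheorem} \label{group}
Let $n$ be as in Theorem \ref{main}. There are a group $Q$ and a closed aspherical $n$-manifold $M$ so that
\begin{enumerate}
\item $\pi_1M$ is a central extension of a finite index subgroup of $Q$, with kernel $\Z$;
\item every finite index subgroup of $Q$ has trivial center; and
\item no finite index subgroup of $Q$ acts properly and cocompactly on a contractible manifold factor of dimension $n-1$.
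\end{enumerate}
\end{maintheorem}

The construction starts from the principle of Davis and Hillman \cite{DH} that bounding a compact aspherical manifold with a given fundamental group is a homological condition. We apply it to a circle bundle over one of Cappell's fake copies of $\RP^{4k+1} \# \RP^{4k+1}$ \cite{Ca74a}. The condition takes no notice of the circle action, so we obtain an aspherical filling whether or not the action extends. We enlarge this filling so that its fundamental group, modulo the fiber, has no nontrivial finite quotients. We then close it up by the reflection group trick \cite{Da83}. The group $Q$ is not virtually torsion-free, and Cappell's obstruction is present in each of its finite index subgroups.

Several ingredients come from earlier work. The use of Cappell's UNil classes to obstruct actions on aspherical manifolds is due to Block and Weinberger \cite{BW}, and its application to circle actions is due to \cite{CWY}. Our way of isolating these classes by the Farrell-Jones Conjecture follows Connolly, Davis, and Khan \cite{CDK}. Mess \cite{Me} used the reflection group trick to produce aspherical manifolds whose groups are not residually finite. Our treatment of ends is modeled on the projective surgery of Pedersen and Ranicki \cite{PR}. For recent examples of a different kind, with nontrivial center and a nonzero Stiefel-Whitney number, see Bustamante \cite{Bu}.

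Section \ref{background} collects the results we quote. Section \ref{construction} constructs $Q$ and $M$ and proves parts (1) and (2) of Theorem \ref{group}. Section \ref{obstruction} associates a surgery obstruction to finite index subgroups of $Q$ and shows that it is never in the image of assembly. Section \ref{factors} shows that an action on a manifold factor would put it in that image. Section \ref{conclusion} completes the proofs of the results above.

\section{Torus actions, aspherical fillings, and assembly maps} \label{background}

A manifold factor of dimension $d$ is a retract of a manifold, hence an ENR, and it is a homology $d$-manifold by the K\"unneth theorem. Thus it satisfies Poincar\'e and Alexander duality \cite[Chapter V]{Br}.

\begin{theorem}[Conner-Raymond \cite{CR70}, \cite{CR71}] \label{CR}
Suppose $T^r$ acts effectively on a closed aspherical manifold $M$. Then an orbit map embeds $\pi_1T^r$ as a central subgroup of $\pi_1M$, and $\pi_1M/\pi_1T^r$ acts properly and cocompactly on a contractible space $X$ with $X \times \R^r \cong \wt M$.
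\end{theorem}

\begin{lemma} \label{smith}
Let $\Pi$ act properly and cocompactly on a contractible manifold factor $X$. Let $g \in \Pi$ have prime order $p$ and centralizer $C$.
\begin{enumerate}
\item If $C = \Pi$, then $g$ acts trivially.
\item If $p = 2$ and $C$ is virtually $\Z^f$ with $f \leq 2$, then $X^g$ is homeomorphic to $\R^f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Smith theory \cite[Chapters III and V]{Bo}, $X^g$ is an $\F_p$-acyclic orientable cohomology manifold over $\F_p$, say of dimension $k$. So $H^j_c(X^g;\F_p)$ is nonzero exactly when $j = k$. The group $C$ acts properly and cocompactly on $X^g$, and hence
$$
H^*_c(X^g;\F_p) \cong H^*(C;\F_pC),
$$
since both sides are the equivariant sheaf cohomology of $X^g$ with coefficients in $\F_pC$. The same formula holds for $X$ and $\Pi$.

In case (1) it follows that $k = \dim X$. A proper closed subset of $X$ has no compactly supported cohomology in that degree, so $X^g = X$. In case (2) it follows that $k = f$. A second countable cohomology manifold of dimension at most two is a manifold \cite[V.16]{Br}, and an $\F_2$-acyclic one is Euclidean space.
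\end{proof}

Let $\FJ$ be the class of groups which satisfy the Farrell-Jones Conjecture in $K$- and $L$-theory, with coefficients and with finite wreath products. We use the following facts; see \cite{BL} and the survey \cite{Lu25}.
\begin{itemize}
\item $\FJ$ contains the CAT(0) groups, that is, the groups which act properly, cocompactly, and isometrically on a finite dimensional CAT(0) space.
\item $\FJ$ is closed under subgroups, finite index overgroups, finite products, and directed unions.
\item If $p : \Pi \to \Pi'$ is onto, and $\FJ$ contains $\Pi'$, the kernel of $p$, and the preimage of each infinite cyclic subgroup, then $\Pi \in \FJ$.
\end{itemize}

\begin{theorem}[Davis-Hillman {\cite[Section 4]{DH}}] \label{filling}
Let $(K(\pi,1),Y)$ be a Poincar\'e pair of dimension at least five, where $Y$ is a nonempty closed manifold and $\pi \in \FJ$. Then $Y$ bounds a compact aspherical manifold with fundamental group $\pi$, so that the inclusion of the boundary induces the given map $\pi_1Y \to \pi$.
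\end{theorem}

We write $L_j(\Pi)$ for the quadratic $L$-group $L_j^{\langle -\infty \rangle}(\Z\Pi)$ with trivial orientation character, and regard all surgery obstructions as lying in these groups. Let $H^\Pi_*$ be the equivariant homology theory with $H^\Pi_*(\Pi/K) = L_*(K)$ \cite{DL}. Let $\uE\Pi$ and $E_{vc}\Pi$ be the classifying spaces for the families of finite and of virtually cyclic subgroups. If $\Pi \in \FJ$, then $H^\Pi_*(E_{vc}\Pi) \to L_*(\Pi)$ is an isomorphism.

\begin{definition}
An element of $L_j(\Pi)$ is {\em assembled} if it lies in the image of $H_j^\Pi(\uE\Pi) \to L_j(\Pi)$.
\end{definition}

The Shaneson-Ranicki splitting \cite{Ra73} gives, for a $K$-CW-complex $Y$, a natural isomorphism
$$
H_j^{K \times \Z}(Y \times \R) \cong H_j^K(Y) \oplus H^K_{j-1}(Y).
$$
When $Y$ is a point, this is the splitting $L_j(K \times \Z) \cong L_j(K) \oplus L_{j-1}(K)$, in which the second summand is included by taking the product of a surgery problem with $S^1$. Iterating, we see that
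\begin{equation} \label{shaneson}
H_*^{K \times \Z^s}(\R^s) \xrightarrow{\cong} L_*(K \times \Z^s),
\end{equation}
and that $\theta \in L_j(K)$ is assembled if and only if $\theta \times T^s \in L_{j+s}(K \times \Z^s)$ is assembled.

The {\em commensurator} of an infinite virtually cyclic subgroup $D$ of $\Pi$ is the group of all $g \in \Pi$ for which $D \cap gDg^{-1}$ is infinite.

\begin{lemma} \label{separate}
Let $\Pi \in \FJ$, and let $D_1, \dots, D_q$ be infinite dihedral subgroups so that, for $k \neq l$, every conjugate of $D_k$ meets $D_l$ in a finite group. Suppose that the commensurator of $D_k$ is a product $N_k = D_k \times \Z^s$. Let $\theta_k \in L_j(N_k)$. If the sum of the images of the $\theta_k$ in $L_j(\Pi)$ is assembled, then each $\theta_k$ is assembled.
\end{lemma}

\begin{proof}
The pushout of L\"uck and Weiermann \cite[Theorem 2.3]{LW} gives
$$
H_j^\Pi(E_{vc}\Pi, \uE\Pi) \cong \bigoplus_{D} H_j^{N}(E_{[D]}N, \uE N).
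$$
Here $D$ runs over the infinite virtually cyclic subgroups, up to conjugacy and up to having infinite intersection, and $N$ is the commensurator of $D$. The space $E_{[D]}N$ classifies the family of virtually cyclic subgroups of $N$ which are finite or have infinite intersection with $D$.

The groups $D_k$ index distinct summands. For $D_k$ the family consists of the subgroups of $D_k$, so we may take $E_{[D_k]}N_k = \R^s$. By \eqref{shaneson}, we may regard $\theta_k$ as an element of $H_j^{N_k}(\R^s)$. Since $\Pi \in \FJ$, the hypothesis says that the sum of the $\theta_k$ vanishes in $H_j^\Pi(E_{vc}\Pi, \uE\Pi)$. Thus each $\theta_k$ vanishes in $H_j^{N_k}(\R^s, \uE N_k)$, and so comes from $H_j^{N_k}(\uE N_k)$.
\end{proof}

\section{The construction of the manifolds} \label{construction}

For the rest of the paper, write
$$
n - 1 = d = m + f, \qquad m \equiv 2 \ (\mathrm{mod}\ 4), \quad m \geq 6, \quad f \in \{0,1,2\}.
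$$
This is possible exactly for the values of $n$ in Theorem \ref{main}. The reader who wants only a seven-dimensional example may take $m = 6$ and $f = 0$.

\subsection{A group with no finite quotients}

Let $D = \langle a, b \mid a^2, b^2 \rangle$ be the infinite dihedral group. Burger and Mozes \cite{BM} constructed a finite nonpositively curved 2-complex whose fundamental group $H$ is infinite and simple. Fix a nontrivial element of $H$; it has infinite order. Let $G$ be obtained from $D * \langle t \rangle$ by amalgamating three copies of $H$, identifying the three copies of this element with $t$, $at$, and $bt$.

\begin{lemma} \label{G}
\begin{enumerate}
\item $G$ has no proper subgroup of finite index.
\item $BG$ is obtained from $BD$ by attaching finitely many 1-cells and 2-cells.
\item The commensurator of $D$ in $G$ is $D$.
\item $G$ is a CAT(0) group.
\end{enumerate}
\end{lemma}

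\begin{proof}
(1) A homomorphism to a finite group kills the copies of $H$, hence $t$, $at$, and $bt$, hence all of $G$.

(2) Join three copies of the 2-complex to $BD \vee S^1$ by cylinders. The result is aspherical since the edge groups inject. Collapsing a forest removes the new 0-cells.

(3) Every nontrivial element of $\langle t \rangle$, $\langle at \rangle$, or $\langle bt \rangle$ has nonzero exponent sum in $t$. So a nontrivial element of $D$ fixes just one vertex of the Bass-Serre tree, and the commensurator of $D$ lies in the stabilizer $D * \langle t \rangle$ of that vertex. A free factor is malnormal.

(4) The group $D * \langle t \rangle$ acts properly and cocompactly on a tree, and an amalgam of CAT(0) groups over an infinite cyclic group is a CAT(0) group \cite[Chapter II.11]{BH}.
\end{proof}

\subsection{The group $Q$}

Let $\B^j$ be the closed unit ball in $\R^j$. Let $D$ act on $\R \times \B^{m-1}$ by
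$$
a(x,y) = (-x,-y), \qquad b(x,y) = (2-x,-y).
$$
This preserves the orientation, since $m$ is even. The quotient $O$ is an orbifold with two singular points, both in the interior. Its boundary is $\RP^{m-1} \# \RP^{m-1}$, with fundamental group $D$.

Cappell \cite{Ca74a}, \cite{Ca74b} showed that $L_m(D)$ is not finitely generated when $m \equiv 2 \pmod 4$. (The decoration is immaterial, as the Whitehead group and the reduced lower $K$-groups of $D$ vanish.) On the other hand, $\uE D = \R$, and $H_m^D(\R)$ is finitely generated by the Mayer-Vietoris sequence. We may therefore fix an element
$$
\theta \in L_m(D) \text{ which is not assembled.}
$$
By Wall's realization theorem \cite[Theorem 5.8]{Wa}, there are a $PL$ cobordism $W$ from $\partial O$ to a manifold $Y$ and a degree one normal map $W \to \partial O \times I$ with surgery obstruction $\theta$, which is the identity on $\partial O$ and restricts to a homotopy equivalence $h : Y \to \partial O$. We regard it as a normal map
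\begin{equation} \label{wall}
W \to \Cyl(h)
\end{equation}
to the mapping cylinder of $h$, equal to the identity on both ends.

Attach 1-handles and 2-handles to $Y \times I$ along $Y \times \{1\}$, one for each cell in Lemma \ref{G}(2). This gives an oriented $m$-dimensional $PL$ cobordism $V$ from $Y$ to a manifold $Y'$, with $\pi_1V = G$ and
\begin{equation} \label{pushout}
BD \cup_Y V \simeq BG,
\end{equation}
where the left side is a homotopy pushout. Let $J$ be the $G$-space obtained by gluing $G \times_D (\R \times \B^{m-1})$ to the universal cover of $\Cyl(h) \cup_Y V$ along the preimage of $\partial O$. Thus
$$
J/G = O \cup \Cyl(h) \cup V.
$$
The Borel construction of $J$ is the left side of \eqref{pushout}, so $J$ is contractible.

We now apply the reflection group trick \cite{Da83}, \cite[Chapter 11]{Da08}. Put $G_f = G \times \Z^f$. Choose a flag $PL$ triangulation $L$ of $Y' \times T^f$, with vertex set $S$, and let $\wt L \subset J \times \R^f$ be its preimage. The group $G_f$ acts freely on $\wt L$. Let $\cW$ be the right-angled Coxeter group with a generator for each vertex of $\wt L$, two generators commuting when the vertices are adjacent. Define
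$$
Q = \cW \rtimes G_f, \qquad Q_0 = \ker(Q \to (\Z/2)^S),
$$
where the homomorphism kills $G_f$ and sends a generator of $\cW$ to the basis element given by its image in $S$.

The {\em mirror} of a vertex of $\wt L$ is its dual cell. Let
$$
X_0 = (\cW \times J \times \R^f)/\sim,
$$
where $(w,x) \sim (wv,x)$ if $x$ lies in the mirror of $v$. The space $J \times \R^f$ is contractible, a set of mirrors has a common point exactly when the corresponding generators commute, and all nonempty intersections of mirrors are contractible. By Davis's theorem these conditions imply that $X_0$ is contractible. The group $Q$ acts on it properly and cocompactly. The stabilizer of a point in a mirror is generated by the vertices of a simplex of $\wt L$, and so meets $Q_0$ trivially.

\begin{lemma} \label{Q}
\begin{enumerate}
\item The commensurator of $D$ in $Q$ is $D \times \Z^f$.
\item Every finite index subgroup of $Q$ contains $G$ and has trivial center.
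\item $Q \in \FJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of infinite order in $G_f$ commutes with no nontrivial $w \in \cW$. Otherwise it would preserve the finite set of vertices which occur in a reduced word for $w$.

(1) Suppose $wg$ commensurates $D$, with $w \in \cW$ and $g \in G_f$. Projecting to $G_f$ and using Lemma \ref{G}(3), we find that $g \in D \times \Z^f$. So $w$ commensurates $D$, and $w(ab)^jw^{-1} = (ab)^l$ for some nonzero $j$ and $l$. Projecting again gives $j = l$, whence $w = 1$.

(2) A finite index subgroup $\Pi$ contains $G$ by Lemma \ref{G}(1). A central element of $\Pi$ centralizes $D$, so it lies in $\Z^f$ by part (1). It also centralizes the nontrivial group $\Pi \cap \cW$, so it is trivial.

(3) The group $G_f$ is a CAT(0) group, and $\cW$ is a directed union of finitely generated Coxeter groups, which are CAT(0) groups. It remains to treat $\cW \rtimes \langle g \rangle$ for $g \in G_f$ of infinite order. Write $\cW_\Sigma$ for the subgroup generated by a set $\Sigma$ of vertices. Then $\cW \rtimes \langle g \rangle$ is the directed union of the groups $\cW_\Sigma \rtimes \langle g \rangle$, where $\Sigma$ is a finite union of $\langle g \rangle$-orbits.

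Since $\wt L$ is locally finite, for large $N$ we can partition $\Sigma$ into finite sets $\Sigma_j = g^{Nj}\Sigma_0$, $j \in \Z$, with no edge between $\Sigma_j$ and $\Sigma_l$ when $|j - l| > 1$. The finite index subgroup $\cW_\Sigma \rtimes \langle g^N \rangle$ is then the HNN extension of $\cW_{\Sigma_0 \cup \Sigma_1}$ which identifies $\cW_{\Sigma_0}$ with $\cW_{\Sigma_1}$. The Davis complexes of these two subgroups are equivariantly isometric convex subcomplexes of the Davis complex of $\cW_{\Sigma_0 \cup \Sigma_1}$. By the equivariant gluing theorem \cite[Chapter II.11]{BH}, the HNN extension is a CAT(0) group.
\end{proof}

\subsection{The manifold $M$}

The space $X_0$ need not be a manifold along the copies of the mapping cylinder. After passing to a circle bundle, Theorem \ref{filling} lets us remove this defect.

\begin{proposition} \label{M}
There are a closed aspherical $n$-manifold $M$ and a central extension $1 \to \Z \to \pi_1M \to Q_0 \to 1$.
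\end{proposition}

\begin{proof}
The Klein bottle group $\wh D = \langle a, b \mid a^2 = b^2 \rangle$ is a central extension of $D$ with kernel generated by $z = a^2$. By Lemma \ref{G}(2), $H^3(BG,BD;\Z) = 0$, so the class of this extension is the restriction of a class in $H^2(G;\Z)$. Let $\wh G$ be the corresponding central extension of $G$. Pull back the principal circle bundle $B\wh G \to BG$ to get circle bundles $\wh{\partial O}$, $\wh Y$, $\wh V$, and $\wh Y'$ over $\partial O$, $Y$, $V$, and $Y'$.

Let $\wh D$ act on $\R \times (\R \times \B^{m-1})$, through $D$ on the second factor, and with both $a$ and $b$ translating the first factor by $1/2$. The quotient is a disc bundle over the Klein bottle, and its boundary is $\wh{\partial O}$. Since $h$ lifts to a homotopy equivalence $\wh Y \to \wh{\partial O}$, the pair $(B\wh D, \wh Y)$ is a Poincar\'e pair of dimension $m+1$. The group $\wh D$ is a CAT(0) group, so Theorem \ref{filling} gives a compact aspherical manifold $Z$ with $\partial Z = \wh Y$ and $\pi_1\wh Y \xrightarrow{\cong} \pi_1Z = \wh D$.

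Put $Z' = Z \cup_{\wh Y} \wh V$. Passing to circle bundles in \eqref{pushout} shows that $Z' \simeq B\wh G$. The boundary of $Z' \times T^f$ is a circle bundle over $L$. Hence its universal cover $\wt{Z'} \times \R^f$ is a contractible $n$-manifold whose boundary is an $\R$-bundle over $\wt L$. Take as mirrors the preimages of the dual cells of $\wt L$, and form
$$
\wh X = (\cW \times \wt{Z'} \times \R^f)/\sim
$$
as before. Each nonempty intersection of mirrors is the product of a dual cell with $\R$. So $\wh X$ is a contractible manifold without boundary.

The group $\wh Q = \cW \rtimes (\wh G \times \Z^f)$ acts properly and cocompactly on $\wh X$. The element $z$ acts trivially on $\wt L$, so it is central in $\wh Q$, and $\wh Q/\langle z \rangle = Q$. Every nontrivial point stabilizer is conjugate to a subgroup of $\cW$ generated by the vertices of a simplex. Thus the preimage of $Q_0$ in $\wh Q$ acts freely, and we let $M$ be the quotient.
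\end{proof}

Proposition \ref{M} and Lemma \ref{Q}(2) prove parts (1) and (2) of Theorem \ref{group}.

\section{A surgery obstruction which survives in finite covers} \label{obstruction}

We single out the features of $X_0$ which will be used later.

\begin{definition} \label{model}
A {\em Poincar\'e model} for a group $\Pi$ is a contractible, proper, cocompact $\Pi$-CW-complex $X_0$ with the following properties.
\begin{itemize}
\item The action is free outside a nonempty invariant family of disjoint {\em tubes}. Each tube is a copy of $\B^m \times \R^f$ which meets the rest of $X_0$ along $S^{m-1} \times \R^f$. Its stabilizer is $\Z/2 \times \Z^f$, acting by $\pm 1$ on $\B^m$ and by a lattice of translations on $\R^f$.
\item Let $P$ be the quotient by $\Pi$ of the complement of the open tubes, and let $\partial P$ be the image of their boundaries. Then $(P,\partial P)$ is a finite oriented Poincar\'e pair of dimension $d$.
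\end{itemize}
\end{definition}

\begin{proposition} \label{nonvanishing}
Let $\Pi \subset Q_0$ be a normal subgroup of finite index in $Q$. Then $X_0$ is a Poincar\'e model for $\Pi$. Moreover, there is a degree one normal map to $(P,\partial P)$, restricting to a homeomorphism on the boundary, whose surgery obstruction $\Theta \in L_d(\Pi)$ has the property that $\Theta \times T^r$ is not assembled for any $r \geq 0$.
\end{proposition}

\begin{proof}
By Lemma \ref{Q}(2), $\Pi \cap G_f = G \times \Lambda$, where $\Lambda$ has finite index in $\Z^f$. The group $\Pi$ acts freely on the translates of the mirrors. For the tubes, take the $Q$-translates of the products with $\R^f$ of small balls about the fixed points of $a$ and $b$ in $\R \times \B^{m-1}$. Their stabilizers in $\Pi$ are $Q$-conjugates of $\langle a \rangle \times \Lambda$ and $\langle b \rangle \times \Lambda$.

The copies in $X_0$ of the universal cover of $\Cyl(h) \times T^f$ are permuted transitively by $Q$, with stabilizer $D \times \Z^f$. Let $g_1, \dots, g_q$ represent the double cosets $\Pi \backslash Q / (D \times \Z^f)$, and put
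$$
D_k = g_kDg_k^{-1}, \qquad N_k = g_k(D \times \Lambda)g_k^{-1}.
$$
Then $P$ is the union of a compact manifold and $q$ copies of $\Cyl(h) \times \R^f/\Lambda$, attached along boundary components. The $k$-th copy has fundamental group $N_k$. Orient the translate of $J \times \R^f$ by $w \in \cW$ according to the parity of the length of $w$. These orientations fit together and are preserved by $Q_0$. Since $h$ is an orientation preserving homotopy equivalence, $(P,\partial P)$ is an oriented Poincar\'e pair.

Replace each copy of $\Cyl(h) \times \R^f/\Lambda$ by $W \times \R^f/\Lambda$. The result is a compact manifold. It has a degree one normal map to $P$, given by \eqref{wall} on the new pieces and by the identity elsewhere. By additivity, its surgery obstruction $\Theta$ is the sum of the images of the elements $\theta \times T^f \in L_d(N_k)$.

We apply Lemma \ref{separate} to $\Pi \times \Z^r$, which is in $\FJ$ by Lemma \ref{Q}(3). By Lemma \ref{Q}(1), the commensurator of $D_k$ in this group is $N_k \times \Z^r \cong D_k \times \Z^{f+r}$. If $g \in \Pi$ and $gD_kg^{-1} \cap D_l$ is infinite, then $g_l^{-1}gg_k \in D \times \Z^f$, and so $k = l$. Thus, if $\Theta \times T^r$ were assembled, then $\theta \times T^{f+r}$ would be assembled, and hence so would $\theta$. This is contrary to the choice of $\theta$.
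\end{proof}

\section{Proper actions on manifold factors} \label{factors}

In this section we compare a Poincar\'e model with an action on a manifold factor. The fixed sets of such an action may be wildly embedded, so we cannot remove tubular neighborhoods of them. Instead we work with the homology of the ends of their complement.

\begin{theorem} \label{vanishing}
Let $X_0$ be a Poincar\'e model for $\Pi$. Suppose that $\Pi$ acts properly and cocompactly on a contractible space $X$, that $X \times \R^r$ is a $(d+r)$-manifold for some $r \geq 1$, and that the action preserves the orientation. Let $\Theta \in L_d(\Pi)$ be the surgery obstruction of a degree one normal map to $(P,\partial P)$ which restricts to a homeomorphism on the boundary. Then $\Theta \times T^r$ is assembled.
\end{theorem}

We assume the hypotheses of the theorem throughout this section.

\subsection{The complement of the fixed sets}

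By Smith theory, every finite $p$-subgroup of $\Pi$ has a nonempty connected fixed set in $X_0$. It follows that every nontrivial finite subgroup of $\Pi$ has order two, that involutions correspond bijectively to tubes, and that the centralizer of an involution is the stabilizer of its tube.

Let $a_1, \dots, a_\ell$ represent the conjugacy classes of involutions, and let $C_i \cong \Z/2 \times \Z^f$ be the centralizer of $a_i$. Then $\partial P$ has components $\partial_iP = \RP^{m-1} \times T^f$, with fundamental groups $C_i$. By the van Kampen and Mayer-Vietoris theorems, the complement $\wt P$ of the open tubes is simply connected and is homotopy equivalent to a wedge of $(m-1)$-spheres, one from the boundary of each tube.

Let $F \subset X$ be the union of the fixed sets of the involutions. It is a locally finite disjoint union of closed copies of $\R^f$, by Lemma \ref{smith}(2). Put
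$$
X^\circ = (X - F)/\Pi.
$$
For each $i$, choose connected open $C_i$-invariant neighborhoods $U_{i,1} \supset U_{i,2} \supset \cdots$ of $X^{a_i}$, whose images form a neighborhood basis of the compact set $X^{a_i}/C_i$ in $X/C_i$. Take them small enough that the sets $gU_{i,1}$, for all $i$ and all $gC_i \in \Pi/C_i$, are disjoint. The sets
$$
E_k = \coprod_i (U_{i,k} - X^{a_i})/C_i \subset X^\circ
$$
form a basis of neighborhoods of infinity in $X^\circ$. An inverse sequence of groups is {\em pro-zero} if each term receives the zero map from some later term.

\begin{lemma} \label{homology}
\begin{enumerate}
\item $\wt H_j(X - F)$ vanishes for $j \neq m-1$. For $j = m-1$ it is free abelian, with one basis element for each involution.
\item The sequences $\{\wt H_j(U_{i,k})\}_k$ are pro-zero for all $j$.
\item The sequence $\{\wt H_j(U_{i,k} - X^{a_i})\}_k$ is pro-zero for $j \neq m-1$. For $j = m-1$ it is pro-isomorphic to $\Z$, and a generator maps to the basis element of $H_{m-1}(X - F)$ given by $a_i$.
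\end{enumerate}
\end{lemma}

\begin{proof}
By Alexander duality, $H_j(X, X - F) \cong H_c^{d-j}(F)$, which gives (1). The subgroup $\Z^f \subset C_i$ acts freely on $X$, and $X^{a_i}/\Z^f$ is a compact ANR in the ANR $X/\Z^f$. So each neighborhood of it contains a smaller one which deforms into it within the larger one. Lifting the deformation gives (2), since $X^{a_i}$ is contractible. Finally, $H_j(U_{i,k}, U_{i,k} - X^{a_i}) \cong H_c^{d-j}(X^{a_i})$ for all $k$, so (3) follows from (2) and the exact sequence of the pair.
\end{proof}

Both $(X^\circ,E_k)$ and $(P,\partial P)$ have classifying maps to the pair $(B\Pi, \coprod BC_i)$, formed using a mapping cylinder.

\begin{lemma} \label{map}
For some $k$, the classifying map of $(X^\circ,E_k)$ lifts up to homotopy to a map of pairs $\varphi : (X^\circ,E_k) \to (P,\partial P)$.
\end{lemma}

\begin{proof}
Let $A_i$ be a $\Z C_i$-module for each $i$. These give a local system $A_\partial$ on $E_k$. Put $A = \bigoplus_i \Z\Pi \otimes_{\Z C_i} A_i$. The inclusion of coefficients, followed by the coboundary, gives a map
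$$
\delta : \varinjlim_k H^j(E_k;A_\partial) \to \varinjlim_k H^{j+1}(X^\circ,E_k;A) = H_c^{j+1}(X^\circ;A).
$$
We claim that $\delta$ is an isomorphism for $j \geq m-1$.

Put $p = d-1-j$, so that $p \leq f \leq 2$. Poincar\'e duality (see \cite[Chapter V]{Br} and \cite{La}) identifies $\delta$ with the natural map $H_p^\infty(A_\partial) \to H_p(X^\circ;A)$. Here the homology at infinity fits in an exact sequence
$$
0 \to {\varprojlim}^1 H_{p+1}(E_k;A_\partial) \to H_p^\infty(A_\partial) \to \varprojlim H_p(E_k;A_\partial) \to 0.
$$
By Lemma \ref{homology}(3), in degrees at most $m-2$ the sequence $\{H_*(E_k;A_\partial)\}$ is pro-isomorphic to $\bigoplus_i H_*(C_i;A_i)$. Since $p + 1 \leq m-2$, it follows that $H_p^\infty(A_\partial) \cong \bigoplus_i H_p(C_i;A_i)$. By Lemma \ref{homology}(1), $H_p(X^\circ;A) \cong H_p(\Pi;A)$. The claim is now Shapiro's lemma.

We lift simultaneously through the Moore-Postnikov towers of $\partial_iP \to BC_i$ and $P \to B\Pi$. The homotopy fibers are $S^{m-1}$ and $\wt P$. The cohomology of $E_k$ vanishes above degree $d$, and that of $(X^\circ,E_k)$ vanishes above degree $d+1$. So obstructions can arise only from the homotopy groups $\pi_j$ of the fibers with $m-1 \leq j \leq d$. Fix such a $j$ and put $A_i = \pi_jS^{m-1}$. Since $d \leq m+2 \leq 2m-4$, the group $\pi_j$ of a wedge of $(m-1)$-spheres is the direct sum of those of the spheres. Thus $\pi_j\wt P = A$.

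Suppose the map of pairs has been lifted through the previous stages. The obstruction to the next lift on $E_k$ is a class $o \in H^{j+1}(E_k;A_\partial)$. Its image in $H^{j+1}(E_k;A)$ is the restriction of the corresponding obstruction on $X^\circ$, so $\delta o = 0$. By the claim, $o$ vanishes after increasing $k$. Choose a lift on $E_k$. The obstruction to extending its image over $X^\circ$ lies in $H^{j+1}(X^\circ,E_k;A)$. Changing the lift on $E_k$ by $x \in H^j(E_k;A_\partial)$ changes this obstruction by $\pm\delta x$. By the claim, it can be made zero after increasing $k$ again. This completes the inductive step, and $k$ is increased only finitely often.
\end{proof}

The product $\cN = X^\circ \times T^r$ is an oriented manifold of dimension $e = d + r \geq 7$. By topological transversality \cite{KS}, it has an exhaustion $\cN_0 \subset \cN_1 \subset \cdots$ by compact codimension zero submanifolds with bicollared boundaries, each lying in the interior of the next. Let $\cE_j$ be the closure of $\cN - \cN_j$. We may assume that $\cE_0 \subset E_k \times T^r$. Write $P' = P \times T^r$. Then $\varphi \times \id$ restricts to maps
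$$
\varphi_j : (\cN_j,\partial\cN_j) \to (P',\partial P') \qquad \text{and} \qquad \cE_j \to \partial P'.
$$

Put $\Pi' = \Pi \times \Z^r$ and $C_i' = C_i \times \Z^r$. For a space mapping to $P'$, its {\em kernel complex} $K(-)$ is the desuspended mapping cone of the induced map on chains with coefficients in $\Z\Pi'$. For a space mapping to $\partial P'$, the kernel complex is defined in the same way over each ring $\Z C_i'$. We treat these $\ell$ complexes as a single object, and write $\Z\Pi' \otimes K(-)$ for the direct sum of the induced complexes.

\begin{lemma} \label{kernels}
With a suitable orientation of $X$, the maps $\varphi_j$ have degree one. The complex $K(\cN)$ is contractible, and the sequence $\{H_*K(\cE_j)\}_j$ is pro-zero.
\end{lemma}

\begin{proof}
Consider the maps
$$
H^d\bigl(B\Pi, \textstyle\coprod BC_i\bigr) \to H^d(P,\partial P) \xrightarrow{\varphi^*} H_c^d(X^\circ).
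$$
The first is an isomorphism, by excision in the Borel construction of $X_0$. The composite is an isomorphism, by excision in the Borel construction of $X$ and Lemma \ref{homology}(2). So $\varphi^*$ is an isomorphism of infinite cyclic groups, which proves the first assertion.

It follows that the part of $\partial\cN_j$ lying over $\partial_iP \times T^r$ maps to it with degree one, and hence surjectively on homology with coefficients in $\Z C_i'$. This holds for all $j$, so the map
$$
H_{m-1}(U_{i,k} - X^{a_i}) \to H_{m-1}(S^{m-1} \times \R^f) = \Z
$$
is onto for all large $k$. Thus the generator in Lemma \ref{homology}(3) maps to a generator. By that lemma, $\{H_*K(\cE_j)\}$ is pro-zero, and the lift $X - F \to \wt P$ of $\varphi$ takes a basis of $H_{m-1}$ to a basis. This lift is therefore a homology equivalence, and $K(\cN)$ is contractible.
\end{proof}

\subsection{The relative surgery obstruction}

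Since $\cN \to P'$ is a homology equivalence and $BTOP$ is an infinite loop space, the stable normal bundle of $\cN$ is pulled back from a bundle over $P'$. This makes each $\varphi_j$ a degree one normal map of pairs.

We write $L_*(\Pi',\{C_i'\})$ for the relative $L$-groups, which fit in an exact sequence
$$
\cdots \to \bigoplus_i L_e(C_i') \to L_e(\Pi') \to L_e(\Pi',\{C_i'\}) \to \bigoplus_i L_{e-1}(C_i') \to \cdots.
$$
We use Ranicki's description of surgery obstructions by quadratic complexes \cite{Ra80}, \cite{Ra81}. The relative obstruction of $\varphi_0$ is represented by the $(e-1)$-dimensional quadratic Poincar\'e complex $(K(\partial\cN_0),\psi_0)$ over the rings $\Z C_i'$, together with the null-cobordism $K(\cN_0)$ of the induced complex over $\Z\Pi'$.

\begin{lemma} \label{ends}
The surgery obstruction of $\varphi_0$ in $L_e(\Pi',\{C_i'\})$ is zero.
\end{lemma}

\begin{proof}
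It suffices to find a finitely dominated null-cobordism of $(K(\partial\cN_0),\psi_0)$ over the rings $\Z C_i'$ whose union with $K(\cN_0)$ over $\Z\Pi'$ is contractible.

By Lemma \ref{kernels}, for large $j$ the map $K(\partial\cN_j) \to K(\cE_0)$ is a composite of $e+1$ chain maps, each of which is zero on homology. Its source is equivalent to a projective complex concentrated in $e+1$ consecutive degrees. Such a composite is null-homotopic. Indeed, the first map is null-homotopic on the lowest chain module, so up to homotopy it factors through the quotient by that module, and one continues by induction.

The part of $\cN$ between $\partial\cN_0$ and $\partial\cN_j$ is a normal cobordism over $\partial P'$. Its kernel is a quadratic cobordism from $(K(\partial\cN_0),\psi_0)$ to $(K(\partial\cN_j),\psi_j)$, and it maps to $K(\cE_0)$. So $\psi_0$ and $\psi_j$ have the same image in the group of $(e-1)$-dimensional quadratic structures on $K(\cE_0)$. By the previous paragraph this image is zero. Hence $\psi_0$ extends to the structure of an $e$-dimensional quadratic pair on
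\begin{equation} \label{pair}
K(\partial\cN_0) \to K(\cE_0).
\end{equation}

Induce this pair to $\Z\Pi'$ and glue it to $K(\cN_0)$. By the Mayer-Vietoris theorem, the underlying complex of the union is $K(\cN)$, which is contractible. Since $K(\partial\cN_0)$ and $K(\cN_0)$ are homotopy finite, so is $\Z\Pi' \otimes K(\cE_0)$. Both the union and the pair given by $K(\cN_0)$ are Poincar\'e, so the five lemma shows that the pair induced from \eqref{pair} is Poincar\'e.

These two properties descend to $R = \Z C_i'$, because $R$ is a direct summand of $\Z\Pi'$ as an $R$-bimodule. To see this, let $K$ be the $i$-th part of $K(\cE_0)$. On the derived category of $R$, the functor $\Hom_R(K,-)$ is a retract of $\Hom_{\Z\Pi'}(\Z\Pi' \otimes_R K, \Z\Pi' \otimes_R -)$. It therefore commutes with direct sums, which means that $K$ is finitely dominated. The mapping cone of the duality map of \eqref{pair} is acyclic after induction, so it is acyclic. Thus \eqref{pair} is the required null-cobordism.
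\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $X_0' = X_0 \times \R^r$, and let $\cT \subset X_0'$ be the product of the union of the tubes with $\R^r$. Consider the commutative diagram with exact rows
$$
\minCDarrowwidth12pt
\begin{CD}
H_e^{\Pi'}(\cT) @>>> H_e^{\Pi'}(X_0') @>>> H_e^{\Pi'}(X_0',\cT) @>>> H_{e-1}^{\Pi'}(\cT) \\
@VV{\cong}V @VV{\alpha}V @VV{\beta}V @VV{\cong}V \\
\bigoplus L_e(C_i') @>>> L_e(\Pi') @>>> L_e(\Pi',\{C_i'\}) @>>> \bigoplus L_{e-1}(C_i').
\end{CD}
$$
The outer maps are isomorphisms by \eqref{shaneson}. By excision, the domain of $\beta$ is the $L$-homology of $(P',\partial P')$, and $\beta$ is the assembly map of this pair.

The relative surgery obstructions of two degree one normal maps to the same Poincar\'e pair differ by an element in the image of the assembly map, since both map to the total surgery obstruction of the pair \cite{Ra79}, \cite[Section 17]{Ra92}. Apply this to $\varphi_0$ and to the product of the given normal map with $T^r$. By Lemma \ref{ends}, the image of $\Theta \times T^r$ in $L_e(\Pi',\{C_i'\})$ is $\beta(y)$ for some $y$.

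The right-hand isomorphism shows that $y$ comes from a class $x \in H_e^{\Pi'}(X_0')$. Then $\Theta \times T^r - \alpha(x)$ comes from $\bigoplus L_e(C_i')$, and the left-hand isomorphism shows that it lies in the image of $\alpha$. So $\Theta \times T^r$ lies in the image of $\alpha$. Since the action on $X_0'$ is proper, $\alpha$ factors through $H_e^{\Pi'}(\uE\Pi')$.
\end{proof}

\section{The Conner-Raymond Conjecture for finite covers} \label{conclusion}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{group}]
Only part (3) remains. Suppose that a finite index subgroup $\Pi$ of $Q$ acts properly and cocompactly on a contractible space $X$, where $X \times \R^r$ is a $(d+r)$-manifold. After passing to a smaller subgroup of finite index, we may assume that $\Pi$ preserves the orientation, lies in $Q_0$, and is normal in $Q$. Let $\Theta$ be given by Proposition \ref{nonvanishing}. That proposition says that $\Theta \times T^r$ is not assembled, while Theorem \ref{vanishing} says that it is.
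\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{tori}]
Let $M$ and $Q$ be as in Theorem \ref{group}, and let $r \geq 1$. The group $\pi_1(M \times T^{r-1})$ maps onto $Q_0$ with central kernel $\Z^r$. Let $\pi$ be a subgroup of finite index, and let $\Pi$ be its image in $Q$. Since $\Pi$ has trivial center, the center of $\pi$ is $\pi \cap \Z^r \cong \Z^r$. Taking $r = 1$ proves Theorem \ref{main}(1).

Suppose that $T^r$ acts effectively on a closed aspherical manifold whose fundamental group is commensurable with $\pi_1(M \times T^{r-1})$. Given any finite cover of this manifold, a finite covering group of $T^r$ acts on it with finite kernel. So we may assume that the fundamental group is a subgroup $\pi$ as above.

By Theorem \ref{CR}, the group $\pi/\pi_1T^r$ acts properly and cocompactly on a contractible manifold factor $X$ of dimension $n-1$. This group maps onto $\Pi$ with finite central kernel. If the kernel acted nontrivially, then the image of $\pi/\pi_1T^r$ in the homeomorphism group of $X$ would have a central element of prime order, contrary to Lemma \ref{smith}(1). Thus $\Pi$ acts properly and cocompactly on $X$, which contradicts Theorem \ref{group}(3).

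A nontrivial circle action becomes effective after dividing by its kernel. Hence the case $r = 1$ proves Theorem \ref{main}(2), and with it Corollary \ref{tori} in dimensions not congruent to 2 modulo 4. In the remaining dimensions, take $r = 2$ and use $M \times S^1$, where $\dim M \geq 9$ and $\dim M \equiv 1 \pmod 4$.
\end{proof}

We end with two remarks on the examples.

\begin{remark}
Theorem \ref{filling} allows any $\theta$ which is not assembled. A more careful choice makes $M$ smooth. Pulling back the circle bundle defines a transfer homomorphism $L_m(D) \to L_{m+1}(\wh D)$. Its target is finitely generated, since $\wh D \in \FJ$ has a finite classifying space. So its kernel is not finitely generated, and we may choose $\theta$ in the kernel.

Carry out the construction of $W$ and $V$ in the smooth category. Surgery and the $s$-cobordism theorem show that $\wh Y$ is diffeomorphic to $\wh{\partial O}$, so we may take $Z$ to be the disc bundle over the Klein bottle. The reflection group trick, applied with a smooth triangulation, then gives a smooth manifold \cite{Da83}. For this choice, $M$ is a union of compact pieces, each of which has a circle action with no fixed points whose orbits represent the central element $z$.
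\end{remark}

\begin{remark} \label{dimensions}
The congruence condition comes from Lemma \ref{smith}(2). Sections \ref{construction} and \ref{obstruction} work equally well with $f = 3$, and produce candidates in the dimensions $n \geq 10$ with $n \equiv 2 \pmod 4$. However, the fixed sets in $X$ are then only known to be cohomology 3-manifolds over $\F_2$, whereas Lemma \ref{homology} needs their integral cohomology. We have not proved that these candidates have no virtual circle action.
\end{remark}

\end{document}
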